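\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\psl}{\mathfrak{psl}}
\newcommand{\bW}{\mathbf W}
\newcommand{\bS}{\mathbf S}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\eps}{\varepsilon}

\newtheorem{dummy}{Dummy}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{cor}[dummy]{Corollary}
\theoremstyle{remark}
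\newtheorem{rem}[dummy]{Remark}

\begin{document}

\title{Sandwiches and the Nottingham group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Loop algebras of finite-dimensional simple Lie algebras occur as graded Lie algebras of pro-$p$ groups in two well-known ways.
Congruence subgroups of simple algebraic groups give classical Lie algebras, and the Nottingham group gives the Witt algebra.
We prove that, for $p>5$, no other simple Lie algebra arises from a pro-$p$ group which is not $p$-adic analytic.
Moreover, if the simple Lie algebra contains a sandwich element then the group is,
modulo a finite normal subgroup, an open subgroup of a Nottingham group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A {\em filtration} of a pro-$p$ group $G$ is a chain $G=G_1\supseteq G_2\supseteq\cdots$ of open normal subgroups,
with trivial intersection, such that $(G_i,G_j)\subseteq G_{i+j}$.
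Group commutators make $L(G)=\bigoplus_{i}G_i/G_{i+1}$ into a graded Lie ring.
Now let $S$ be a finite-dimensional absolutely simple Lie algebra over a finite field $k$ of characteristic $p$.
A grading of $S$ over $\Z/N\Z$, possibly trivial, defines a {\em loop algebra}
\[
\cL=\bigoplus_{i\in\Z}S_{\bar i}\otimes t^i .
\]
We say that $G$ is {\em modelled on} $S$ if, for some filtration of $G$, some such grading and some $n_0$,
the parts of degree at least $n_0$ of $L(G)$ and $\cL$ are isomorphic as graded Lie rings.

There are two standard examples.
If $H$ is a simple algebraic group over $k$ whose Lie algebra is simple,
then the first congruence subgroup of $H(k[[t]])$ is modelled on that Lie algebra.
The {\em Nottingham group} $\cN(k)$, of all $k$-automorphisms $t\mapsto t+a_2t^2+\cdots$ of $k((t))$,
is modelled on the $p$-dimensional Witt algebra, see~\cite{Cam}.
Together with the soluble and the $p$-adic analytic groups, loop groups and the Nottingham group made up
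an early conjectural list of the just infinite pro-$p$ groups of finite width, see~\cite{KLP,BG}.
That list has since been enlarged, by branch groups in~\cite{BG} and by subgroups of $\cN(\Fp)$ related to $\mathfrak{sl}_2$ in~\cite{Er},
but those constructions brought in no further simple Lie algebra.

On the Lie algebra side the picture is much richer.
Thin Lie algebras were introduced in~\cite{CMNS} as a tool for studying groups,
and they turned out to include loop algebras of infinitely many non-classical simple Lie algebras, see~\cite{CM,ACM}.
Mattarei showed in~\cite{Mat} that a thin Lie algebra with second diamond past degree five contains
a nonzero element $y$ with $(\ad y)^2=0$.
In odd characteristic such an element is called a {\em sandwich}.
By a theorem of Premet~\cite{Pr1}, a finite-dimensional simple Lie algebra over an algebraically closed field of characteristic $p>5$
is classical exactly when it has no sandwiches.
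One would like to know which of the many loop algebras with sandwiches come from groups, and from which groups.
Our main result answers both questions for all non-analytic groups.

\begin{theorem}\label{thm:main}
Let $p>5$, and let $G$ be a pro-$p$ group which is modelled on $S$ and is not $p$-adic analytic.
Then one of the following holds:
\begin{itemize}
\item[(i)] $S\otimes_k\bar k$ is the Lie algebra of a simple algebraic group;
\item[(ii)] $S\otimes_k\bar k$ is the Witt algebra, and the quotient of $G$ by a finite normal subgroup
is isomorphic to an open subgroup of $\cN(k)$.
\end{itemize}
\end{theorem}

By the above examples, every simple Lie algebra over $\bar k$ allowed by the theorem does occur.
Because the algebras in~(i) have no sandwiches, we obtain a characterization of the Nottingham group.

\begin{cor}\label{cor:main}
Let $G$ be as in Theorem~\ref{thm:main}, with no nontrivial finite normal subgroup.
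If $S\otimes_k\bar k$ contains a sandwich, then $G$ is isomorphic to an open subgroup of $\cN(k)$.
\end{cor}

The hypothesis that $G$ is not analytic is automatic when $G_i^p\subseteq G_{pi}$ for all $i$, as for the dimension series,
because then the sections $G_i/G_{2i}$ are elementary abelian of unbounded rank.
In general neither that hypothesis nor $p>5$ can be dropped, as we show in Section~\ref{sec:hyp}.

The proof has two parts.
In Section~\ref{sec:field} we construct from $G$ a local field $K$ and a simple Lie algebra $\g$ over $K$,
on which $G$ acts semilinearly.
This rests on a rigidity property of the adjoint module of $S$, which we establish in Section~\ref{sec:simple}.
In Section~\ref{sec:sandwich} we show that, unless $S$ is the Witt algebra, the action of $G$ on $K$ is too close to the identity to matter.
The sandwiches of $\g$ then span an ideal, so there are none, and $\g$ is classical.
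A comparison of $\g$ with $S$ completes the argument.

We write $(g,h)=ghg^{-1}h^{-1}$, let operators act on the left, and assume $p>5$ until Section~\ref{sec:hyp}.
We denote by $F$ the algebraic closure of $k$.

\section{Some properties of restricted simple Lie algebras}\label{sec:simple}

According to the classification~\cite{BW,PS}, a restricted simple Lie algebra over $F$ is either the Lie algebra of a simple algebraic group, or one of
\begin{equation}\label{eq:list}
\bW_m,\qquad \bS_m\ (m\ge3),\qquad \bH_{2m},\qquad \bK_{2m+1},\qquad \psl_n\ (p\mid n).
\end{equation}
In this section $S$ denotes an algebra in the list~\eqref{eq:list}.

We use the realizations of~\cite[Chapter~4]{SF}, in polynomial rings where the $p$th power of each variable is zero.
The algebra $\bW_m$ consists of all vector fields $\sum v_i\partial_i$ in $x_1,\dots,x_m$, and $\bW_1$ is the Witt algebra.
Its subalgebra $\bS_m$ is spanned by the fields $D_{ij}(f)=\partial_j(f)\partial_i-\partial_i(f)\partial_j$.
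The algebra $\bH_{2m}$ consists of polynomials in $x_1,y_1,\dots,x_m,y_m$ modulo constants, with the Poisson bracket $\{x_i,y_i\}=1$.
The algebra $\bK_{2m+1}$ involves a further variable $z$, and has product
\[
[f,v]=\Delta(f)\partial_zv-\Delta(v)\partial_zf+\{f,v\},
\]
where $\Delta$ multiplies a monomial of degree $a$ in the $x_i,y_i$ by $2-a$.
Let $X$ be the product of the $(p-1)$st powers of all variables other than $z$.
The monomial $X$ is omitted from $\bH_{2m}$, and $Xz^{p-1}$ is omitted from $\bK_{2m+1}$ when $p\mid m+2$.
The divergence-free fields are spanned by $\bS_m$ and the $m$ fields $(X/x_i^{p-1})\partial_i$.

These four families have standard gradings $S=\bigoplus_{j=-r}^{s}S_{[j]}$, with negative and positive parts $S_-$ and $S_+$.
Here $r=2$ for $\bK_{2m+1}$, and $r=1$ otherwise.
The algebra $S_+$ is generated by $S_{[1]}$, except that $S_{[2]}$ is also needed for $\bW_1$, see~\cite{Viv}.
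{\em Weights} refer to the standard torus $T$, and are read modulo $p$.
For $\bW_m$ the weight of $x^a\partial_j$ is $a-\eps_j$, and for $\bS_m$ it is the same vector modulo $(1,\dots,1)$.
For $\bH_{2m}$ and $\bK_{2m+1}$ the variables $x_i$ and $y_i$ have weights $\eps_i$ and $-\eps_i$,
and for $\bK_{2m+1}$ the weight also records the degree.

The {\em deficiency} of a monomial, in a given set of variables, is the largest possible degree in those variables minus its actual degree.
If a polynomial is annihilated by all monomials of degree $j$ in those variables, then its monomials have deficiency less than $j$.

We will use the following familiar fact several times.
If two modules are generated by a highest weight vector $c$ and by a lowest weight vector $b$, respectively,
then $c\otimes b$ generates their tensor product.

\begin{lemma}\label{lemma:hom}
Every $S$-module homomorphism $\varphi:S\otimes S\to S$ is a scalar multiple of the Lie product.
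\end{lemma}

\begin{proof}
Let $c$ and $b$ be a highest and a lowest weight vector of $S$, and set $v=\varphi(c\otimes b)$.
It suffices to show $v\in F[c,b]$, and we may modify $\varphi$ by a multiple of the Lie product.
The element $v$ has the weight of $[c,b]$, and commutes with whatever commutes with both $b$ and $c$.
In the graded cases $c\in S_{[s]}$ commutes with all of $S_+$.

For $\psl_n$ take $c=E_{1n}$ and $b=E_{n1}$.
Then $v$ is diagonal and commutes with $E_{ij}$ for $1<i,j<n$, whence $v\in F(E_{11}-E_{nn})$.

For $\bW_m$ take $c=X\partial_m$ and $b=\partial_1$.
If $m=1$ the weight spaces are one-dimensional and we are done.
Otherwise $v$ is a linear combination of $(X/x_1)\partial_m$, $(X/x_m)\partial_1$, and monomial fields $f_j\partial_j$ with $f_j$ free of $x_j$, for $1<j<m$.
Commutation with $x_j^2\partial_j$ for $1<j\le m$ rules out all but the first.

For $\bS_m$ take $c=D_{m-1,m}(X)$ and $b=\partial_1$, and write $v=\sum v_i\partial_i$.
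If $f$ is a monomial of degree two or three in $x_2,\dots,x_m$, then $[f\partial_1,v]=0$, and so $v(f)=f\partial_1v_1$.
Comparing this for $f$ and $x_jf$ we find $fv_j=0$ for $j>1$ and quadratic $f$.
Hence the monomials of those $v_j$ have deficiency at most one in $x_2,\dots,x_m$.
As $v$ has weight $-\eps_1-\eps_{m-1}-\eps_m$, this forces
\[
v=v_1\partial_1+\alpha\,(X/x_1x_m)\,\partial_{m-1}+\beta\,(X/x_1x_{m-1})\,\partial_m .
\]
We may assume $\alpha=0$, and then commutation with $x_m\partial_{m-1}$ gives $\beta=0$.
Now $v_1$ is free of $x_1$, so by its weight $v$ is a multiple of $(x_{m-1}x_m)^{p-1}\partial_1$.
This field is not in $S$ if $m=3$, and does not commute with $x_2^2\partial_m$ if $m>3$.

For $\bH_{2m}$ take $c=X/x_1$ and $b=x_1$.
Then $v$ is a linear combination of monomials $\prod_i(x_iy_i)^{a_i}$.
If $m=1$, then $\{x_1^3,v\}=0$ gives $a_1\ge p-2$.
If $m>1$ and $h$ is a cubic monomial free of $y_1$, then $\{h,v\}=0=\{x_ih,v\}$, and so $h\,\partial_{y_i}v=0$ for all $i$.
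Counting deficiencies gives $a_i=p-1$ for $i>1$, and $a_1\ge p-2$.
In both cases $v$ is a multiple of $X/x_1y_1$, because $X\notin S$.

For $\bK_{2m+1}$ take $b=1$ and $c=c_0z^{p-1}$, where $c_0=X/x_1$ if $p\mid m+2$, and $c_0=X$ otherwise.
Write $v=\sum_{j\le J}v_jz^j$ with $v_J\neq0$.
Since $v$ commutes with all monomials $f$ of degree three or four in the $x_i,y_i$, we have $\{f,v_J\}=0$.
As above, the nonconstant monomials of $v_J$ then have deficiency at most one.
By its weight $v_J=\alpha c_0+\beta$, with $\beta=0$ unless $c_0=X$.
The coefficients of $z^{J-1}$ in $[x_1^3,v]=0$ and $[x_1^6,v]=0$ give
\[
\{x_1^3,v_{J-1}\}=J\beta x_1^3,\qquad \{x_1^6,v_{J-1}\}=4J\beta x_1^6,
\]
and so $J\beta=0$ by the Leibniz rule.
If $\beta\neq0$, then the degree of $v$ modulo $p$ requires $J\equiv-m-2\not\equiv0$, a contradiction.
Hence $\beta=0$, and the degree modulo $p$ requires $J=p-2$.
Thus $v$ has the same leading term as a multiple of $[c,b]$.
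Applying this conclusion to their difference shows that the difference is zero.
\end{proof}

Andersen proved that, for $p>2$, simple restricted modules for the Lie algebra of a reductive group have no restricted self-extensions,
see~\cite{And} and~\cite[II.12.9]{Jan}.
Lin and Nakano obtained an analogue for Cartan types in~\cite{LN}.
We only need the adjoint module, for which we give a direct proof.
We denote restricted enveloping algebras by $u(\ )$.

\begin{lemma}\label{lemma:ext}
We have $\Ext^1_{u(S)}(S,S)=0$.
\end{lemma}

\begin{proof}
For $\psl_n$ this follows from Andersen's theorem for $\mathrm{SL}_n$.
In the other cases suppose that $0\to V\to E\to S\to0$ is a nonsplit restricted extension, with $V\cong S$.
Then any element outside $V$ generates $E$.
We may take the extension class to be homogeneous for the standard grading and for the integral lift of the weight grading,
and it has weight zero for $T$.
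Thus $E$ is graded, and $V$ is a copy of $S$ with its degrees raised by some integer $e$.
For $\bW_m$ and $\bK_{2m+1}$ we have $p\mid e$.

\smallskip
{\em Step 1: we have $e>0$.}
If $e=0$, then $E_s$ splits over $S_{[0]}$ by Andersen's theorem, and a complement to $V\cap E_s$ generates a proper submodule.
If $e<0$, then $E$ is a quotient of the induced module $I=u(S_-)\otimes S_{[s]}$, whose lowest degree is $-r-\kappa$.
Here $\kappa=2$ for $\bH_{2m}$, $\kappa=1$ for $\bS_m$ and for $\bK_{2m+1}$ with $p\mid m+2$, and $\kappa=0$ otherwise.
Hence $-e\le\kappa$.

The lowest component of $I$ is irreducible for $S_{[0]}$ and is the space of $S_-$-invariants, so it lies in every nonzero submodule.
Therefore $-e=\kappa$ implies $E\cong I$, which is impossible because $|u(S_-)|$-dimensional considerations fail:
the number $\dim u(S_-)=p^{\dim S_-}$ does not divide $2\dim S$ in those cases.
There remains $\bH_{2m}$ with $e=-1$.
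Then $I_{-2}$, with weights $\pm\eps_i\pm\eps_j$, would map onto the lowest component of $V$, with weights $\pm\eps_i$, which is absurd.

\smallskip
Consequently, $E$ is generated by $E_{-r}$ under $S_+$.
Each $y\in S$ of degree less than $e-r$ has a unique homogeneous lift $\tilde y\in E$.

\smallskip
{\em Step 2: we have $e\ge3$.}
Suppose $e\le2$, so that $S$ is $\bS_m$ or $\bH_{2m}$.
The lowest component of $V$ lies in $E_{e-1}=S_{[1]}E_{e-2}$.

For $\bS_m$ the multidegrees of $V$ are shifted by a vector $\lambda\in\Z^m$, whose entries have sum $e$ and are congruent to one another modulo $p$.
Each $\lambda-\eps_i$ has the form $a-\eps_j-\eps_l$, where $a$ has nonnegative entries with sum $e+1$.
Hence the entries of $\lambda$ lie between $-1$ and $3$, so they are equal, and $m$ divides $e$.
This is false.

For $\bH_{2m}$ the lowest component of $V$ has integral weights $p\mu\pm\eps_i$, for some $\mu\in\Z^m$.
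Each is a sum of $e+3$ vectors $\pm\eps_j$, whence $\mu=0$ and $e=2$.
Now $E_1=S_{[1]}E_0$ is generated, as an $S_{[0]}$-module, by $y_1^3\cdot\widetilde{x_1^2}$.
Because $3\widetilde{x_1^2}=x_1^3\cdot\tilde y_1$ and $y_1^3\cdot\tilde y_1=0$, this element lies in $S_{[2]}E_{-1}$.
Hence $E_1=S_{[2]}E_{-1}$ is generated by $w=x_1^4\cdot\tilde y_1$, of integral weight $3\eps_1$.
For reasons of weight, $w$ is killed by all root vectors of $S_{[0]}$ which are free of $y_1$.
So the space of integral weight $\eps_1$ in $E_1$ is spanned by $y_1^2\cdot w$ and the $(y_1x_i)\cdot(y_1y_i)\cdot w$ for $i>1$.
That space has dimension $m+1$, a contradiction.

\smallskip
For $c\in S_{[s]}$ and $y$ of degree less than $e-r$ we put $c\circ y=c\cdot\tilde y$.
This product is $S_{[0]}$-equivariant.
If $[c,y]=0$, then $c\circ y$ lies in $V$, and we view it as an element of $S$ of degree $s+\deg y-e$.
In that case
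\begin{equation}\label{eq:circ}
[u,c\circ y]=c\circ[u,y]\quad\text{if $[u,c]=0$ and $\deg u+\deg y<e-r$.}
\end{equation}
It suffices to prove that $S_{[s]}\circ S_{[1]}=0$, and in case of $\bW_1$ also $S_{[s]}\circ S_{[2]}=0$.
Indeed, choose $c\in S_{[s]}$ and $h\in S_{[0]}$ with $[c,h]\ne0$.
Then $c\circ h$ lies outside $V$ and is killed by the generators of $S_+$.
It generates a submodule with degrees at most $s$, which is therefore proper.

\smallskip
{\em Step 3: the case of $\bW_m$.}
Here $e\ge7$, and $x_m^2\partial_m$ generates $S_{[1]}$ as an $S_{[0]}$-module.
The element $v=X\partial_i\circ x_m^2\partial_m$ commutes with every $x_j^2\partial_j$.
Hence a monomial field $x^a\partial_l$ in $v$ has $a_j=p-1$ or $a_j=2\delta_{jl}$ for each $j$.
By its weight, this is only possible if $i\neq m$ and the field is $(X/x_m^{p-1})\partial_i$.
That field does not commute with $x_ix_m^2\partial_m$, whereas $v$ does, so $v=0$.
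For $m=1$ the element $X\partial\circ x^3\partial$ is a multiple of $x\partial$ and commutes with $x^3\partial$, so it vanishes too.

\smallskip
{\em Step 4: in the other cases $c'\circ n=0$, for the following commuting elements.}
For $\bS_m$ take $n=x_m\partial_1$ and $c'=D_{1,m-1}(X)$.
For $\bH_{2m}$ and $\bK_{2m+1}$ take $n=x_1^2$, and let $c'$ be the highest weight vector of $S_{[s]}$ which involves $x_1^{p-1}$,
namely $X/y_1$, $Xz^{p-1}/y_1$ or $Xz^{p-1}$.
Put $v=c'\circ n$.

For $\bS_m$ the field $v=\sum v_i\partial_i$ commutes with $f\partial_1$ for all linear and quadratic monomials $f$ in $x_2,\dots,x_m$.
As in Lemma~\ref{lemma:hom}, this gives $x_iv_j=0$ for $i,j>1$.
Since $v$ has weight $-2\eps_1-\eps_{m-1}+\eps_m$, we get $v_j=0$ for $j>1$.
Then $v_1$ is free of $x_1$, and by its weight it has degrees $0$ and $2$ in $x_{m-1}$ and $x_m$.
The field $w=x_{m-1}(x_1\partial_1-x_{m-1}\partial_{m-1}+x_m\partial_m)\in S_{[1]}$ commutes with $n$, and so $0=[w,v]=x_{m-1}v$.
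Hence $v=0$.

For $\bH_{2m}$ and $\bK_{2m+1}$ the relation $[n,v]=0$ and the weight of $v$ give
\[
v=x_1^\gamma f+x_1^{p-1}y_1^{p-1-\gamma}f',
\]
with $f,f'$ free of $x_1,y_1$.
Here $\gamma=2$ if $c'=Xz^{p-1}$, and $\gamma=3$ otherwise.
Commutation with $x_1^3$, and with $x_1^2x_i$ and $x_1^2y_i$ for $i>1$, shows that $f$ is constant.
If $\gamma=2$ then $f=0$, because $v$ has degree $s-e\not\equiv0\pmod p$.
If $\gamma=3$ and $f\neq0$, then $e=s-1\ge8$.
The operator $(\ad x_1^2y_1)^2+3\ad(x_1^3y_1)$ kills $n$, hence kills $v$ by Equation~\eqref{eq:circ}, but it maps $v$ to $3fx_1^5$.
So $f=0$ in all cases.

Next, $v$ commutes with $x_1h$, where $h$ is $z$ or a quadratic monomial in the $x_i,y_i$ with $i>1$.
This gives $hf'=0$.
By its weight, $f'$ is then a multiple of the top monomial in its variables, and $f'\ne0$ would mean $e=2$.
Hence $v=0$.

\smallskip
{\em Step 5: conclusion.}
By Step~4 and Equation~\eqref{eq:circ} we have $c'\circ[S_{[1]},n]=0$.
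If $c'=Xz^{p-1}$, then $c'$ spans $S_{[s]}$ and is fixed by $\mathfrak{sp}_{2m}$, and equivariance gives $c'\circ S_{[1]}=0$.

Otherwise let $n^-\in S_{[0]}$ be the root vector opposite to $n$, and let $u$ be $x_m^2\partial_1$ or $x_1^3$, as appropriate.
Then $u$ is a highest vector of weight three for the copy of $\mathfrak{sl}_2$ generated by $n$ and $n^-$.
So both $u$ and $[n^-,u]$ lie in $[S_{[1]},n]$.
Applying $n^-$ to $c'\circ u=0$ gives $[n^-,c']\circ u=0$.
As $[n^-,c']$ and $u$ are opposite extreme weight vectors, $S_{[s]}$ has zero product with the whole $S_{[0]}$-module generated by $u$.
For $\bS_m$ and $\bH_{2m}$ that module is $S_{[1]}$, and we are done.

For $\bK_{2m+1}$ with $p\mid m+2$ that module consists of the cubics in the $x_i,y_i$.
It remains to show that $v=(Xz^{p-1}/x_1)\circ x_1z$ vanishes.
Equation~\eqref{eq:circ} implies $[u,c\circ y]=-[y,c\circ u]$ for $u,y\in S_{[1]}$, so $v$ commutes with all those cubics,
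and hence with the monomials of degrees four and six which they generate.
As in Lemma~\ref{lemma:hom}, if $v\neq0$ then its leading term in $z$ involves $1$ or some $Xz^J$.
But $v$ has degree $s+1-e\equiv0\pmod p$, and among those monomials only $Xz^{p-1}$ has such a degree.
It does not belong to $S$, so $v=0$.
\end{proof}

Let $s_4(A_1,\dots,A_4)=\sum_\pi\sgn(\pi)A_{\pi1}\cdots A_{\pi4}$.
It is well known that vector fields in one variable satisfy the {\em standard identity}
\begin{equation}\label{eq:standard}
s_4(\ad a_1,\dots,\ad a_4)\,a_0=0.
\end{equation}
In fact, the left-hand side involves four derivatives in all, while a nonzero expression alternating in four functions needs at least six.

\begin{lemma}\label{lemma:standard}
If $S\ne\bW_1$, then $S$ does not satisfy Equation~\eqref{eq:standard}.
\end{lemma}

\begin{proof}
If $A_1$ commutes with $A_2$ and $A_4$, then $s_4(A_1,\dots,A_4)=-(PQ+QP)$, where $P=[A_1,A_3]$ and $Q=[A_2,A_4]$.
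Take $a_1,\dots,a_4$ to be $\partial_1,\partial_2,x_1\partial_2,x_2\partial_1$ in $\bW_m$ or $\bS_m$;
$x_1,y_1,y_1^2,x_1^2$ in $\bH_{2m}$;
$1,x_1,z,x_1y_1$ in $\bK_{2m+1}$;
and $E_{12},E_{13},E_{23},E_{32}$ in $\psl_n$.
In each case we obtain a nonzero multiple of $(\ad a_1)(\ad a_2)$, which is not zero.
\end{proof}

Our last lemma says that $S$ is not a degeneration of the Lie algebra of a simple algebraic group.

\begin{lemma}\label{lemma:degeneration}
Let $\Lambda$ be a Lie algebra which is free over the valuation ring of a local field $K$ of characteristic $p$,
and whose reduction becomes isomorphic to $S$ over $F$.
Then $\Lambda\otimes\bar K$ is not $\mathfrak{sl}_n$ with $p\nmid n$, nor $\mathfrak{so}_n$, $\mathfrak{sp}_n$, or a Lie algebra of exceptional type.
\end{lemma}

\begin{proof}
Suppose it is.
The dimension of $S$ is $mp^m$, $(m-1)(p^m-1)$, $p^{2m}-2$, $p^{2m+1}$, $p^{2m+1}-1$, or $n^2-2$ with $p\mid n$.
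None of these is $14$, $52$, $78$, $133$ or $248$.
A number $n^2-1$ or $n(n\pm1)/2$ which is a positive multiple of $p^j$ is at least $p^j(p^j-1)/2$.
This excludes the dimensions $mp^m$ and $p^{2m+1}$.

Let $\zeta$ be a complex primitive $p$th root of unity.
If a toral element acts on a module with eigenvalues $a\in\Fp$ of multiplicities $m_a$, call $j\mapsto\sum_am_a\zeta^{aj}$ its character.
In each remaining case $S$ has a toral element whose adjoint character takes a constant value $-\epsilon<0$ for $j\not\equiv0$.
For $\bS_m$ take $x_1\partial_1-x_2\partial_2$, with $\epsilon=m-1$.
For $\bH_{2m}$ and $\bK_{2m+1}$ take $x_1y_1$, with $\epsilon=2$ and $\epsilon=1$, respectively.
For $\psl_n$ take a diagonal matrix having each element of $\Fp$ equally often as an entry, with $\epsilon=2$.

After enlarging $K$ we lift this element to $x\in\Lambda$.
Since $S$ has trivial centre, $\Lambda$ is closed under the $p$-map of $\Lambda\otimes K$.
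The elements $x^{[p]^i}$ converge to a toral element with the same adjoint character.
Let $\chi$ be its character on the natural module.
For $\mathfrak{sl}_n$ we get $|\chi(j)|^2-1=-\epsilon$.
Hence $\epsilon=1$ and $n^2=p^{2m+1}$, which is impossible.
For $\mathfrak{so}_n$ and $\mathfrak{sp}_n$ the character $\chi$ is real, and $\chi(j)^2\mp\chi(2j)=-2\epsilon$.
Hence $|\chi(2j)|>|\chi(j)|$ for all $j\not\equiv0$, which is impossible too.
\end{proof}

\section{A Lie algebra over a local field}\label{sec:field}

From now on $G$ and $S$ are as in Theorem~\ref{thm:main}.
We put $d=\dim S$, $\tau=t^N$ and $C=k[\tau^{\pm1}]$, so that $\cL$ is a free $C$-module of rank $d$.
Note that every graded $C$-module is free.
For $n\ge n_0$ we identify the part of degree at least $n$ of $L(G)$ with $\cL_{\ge n}$.
For $1\ne g\in G$ let $\omega(g)$ be the largest $i$ with $g\in G_i$, and let $\bar g$ be the image of $g$ in $G_i/G_{i+1}$.
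We record three elementary facts.

\begin{itemize}
\item[(L1)]
As $\cL$ is perfect and $\tau$ is invertible, $[\cL_{\ge n},\cL_{\ge n}]\supseteq\cL_{\ge2n+N}$.
In particular, $\cL_{\ge n}$ and $G_n$ are finitely generated.
\item[(L2)]
As $S$ is absolutely simple, $\ad\cL$ generates $\End_C(\cL)$.
Hence $\ad\cL_{\ge n_0}$ generates all components of $\End_C(\cL)$ of degree at least some $l$.
So a closed normal subgroup containing $1\neq g\in G_{n_0}$ contains $G_{\omega(g)+l}$.
\item[(L3)]
An additive map $\beta$ from $\cL$ to $\cL$ or to $\End_C(\cL)$ which commutes with the action of some $\cL_{\ge n}$ is $C$-linear.
In fact, $\beta(c[x,v])=(cx)\cdot\beta(v)=c\,\beta([x,v])$ for homogeneous $c\in C$ and $x$ of large degree.
In the former case $\beta\in C$, by~(L2).
\end{itemize}

The {\em order} of an additive map $\theta$ between filtered spaces is the largest $e$ such that $\theta$ raises all filtration degrees by at least $e$.
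Its {\em symbol} is the induced map of degree $e$ between the associated graded spaces.

\begin{lemma}\label{lemma:module}
There is a complete filtered $\Fp$-space $M$ with $\gr M=\cL$, and an action $\rho$ of $G$ on $M$ which is trivial on $\gr M$,
such that $\rho(g)-1$ has order $\omega(g)$ and symbol $\ad\bar g$ for $1\neq g\in G_{n_0}$.
The algebras $\cL$ and $S$ are restricted, and $p$th powers in $G_{n_0}$ induce the $p$-map on homogeneous elements.
\end{lemma}

\begin{proof}
For $n\ge n_0$ we have $G_n^p\subseteq G_{2n-l}$.
Otherwise $G_n^p\supseteq G_{2n}$ by~(L2), so $G_n$ is a finitely generated powerful group, and $G$ is analytic, see~\cite{DDMS}.

Fix a nonprincipal ultrafilter $\cU$ on the positive integers.
For $j\in\Z$ let $\widetilde M_j$ be the group of sequences $(g_i)$ in $G$ with $g_i\in G_{Np^i+j}$ for $\cU$-almost all $i$.
Put $M=\bigcup_j\widetilde M_j/\bigcap_j\widetilde M_j$, filtered by the images $M_j$ of the $\widetilde M_j$.
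This group is elementary abelian by the previous paragraph, and complete by a diagonal argument.
Division by $\tau^{p^i}$ identifies $M_j/M_{j+1}$ with $\cL_j$.
Conjugation gives the action $\rho$, and its stated properties are clear since $\cL$ has trivial centre.
The last assertion follows from $\rho(g^p)-1=(\rho(g)-1)^p$.
\end{proof}

For the rest of the proof we may therefore assume that $S\otimes_kF$ belongs to the list~\eqref{eq:list}.

Let $\cD$ be the ring of additive maps $M\to M$ of finite order, together with zero.
It is complete, and $\gr\cD$ is the ring $\cE$ spanned by all homogeneous additive maps $\cL\to\cL$.
We wish to lift $C\subseteq\cE$ to a subring of $\cD$ which almost commutes with $G$, and the next lemma removes the obstructions.
Recall that a cocycle $c$ is {\em restricted} if $c(x^{[p]})=x^{p-1}c(x)$.

\begin{lemma}\label{lemma:cocycle}
Let $n\ge n_0$.
Every homogeneous restricted $1$-cocycle $\cL_{\ge n}\to\cE$ restricts to a coboundary on $\cL_{\ge n'}$, for some $n'$.
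\end{lemma}

\begin{proof}
Let $B=C\otimes_{\Fp}C$, and let $I$ be the kernel of the multiplication map $B\to C$.
Let $P=\cL\otimes_{\Fp}\cL^\vee$, where ${}^\vee$ denotes the graded dual.
This is a free $B$-module of rank $d^2$, with a commuting action of $\cL$, and $P^\vee=\cE$.
Let $U_n=u(\cL_{\ge n})$, with augmentation ideal $U_n^+$.
Consider the natural map
\[
Y_n=U_n^+\otimes_{U_n}P\longrightarrow P,
\]
and call its kernel $X_n$.
Homogeneous restricted cocycles $\cL_{\ge n}\to\cE$ are the homogeneous linear forms on $Y_n$, and coboundaries are those which vanish on $X_n$.
So we must show that $X_{n'}\to X_n$ is zero for large $n'$.

By~(L1) the graded $B$-module $Y_n$ is finitely generated.
By~(L3) its image $Q$ in $P$ is independent of $n$, and $P/Q\cong C^\vee\cong B/I$.
As $B/I$ has projective dimension one, $Q$ is projective of rank $d^2$, and $Y_n\cong X_n\oplus Q$.

We examine the fibres of these modules at a point of $B$, given by two homomorphisms $\xi,\eta:C\to F$.
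The algebras $S_\xi=\cL\otimes_{C,\xi}F$ and $S_\eta$ are isomorphic to $S\otimes_kF$.
Put $R=\cL_{\ge n}\otimes_{\Fp}F$ and $R'=\cL_{\ge2n+N}\otimes_{\Fp}F$.
The dual of the fibre of $Y_n$ is the space $Z$ of restricted cocycles $c:R\to\Hom_F(S_\xi,S_\eta)$.

Let $\mathfrak a$ be the ideal of $k[\tau]\otimes_{\Fp}F$ vanishing at $\xi$ and $\eta$.
Since $\mathfrak aR$ acts trivially on $\Hom_F(S_\xi,S_\eta)$, the restriction of $c$ to $\mathfrak aR$ is a module homomorphism.
It vanishes on $[\mathfrak aR,\mathfrak aR]$, which contains $\mathfrak a^2R'$ by~(L1).
Both $R'/\mathfrak aR'$ and $\mathfrak aR'/\mathfrak a^2R'$ are isomorphic to $S_\xi\oplus S_\eta$ if $\xi\ne\eta$, and to $S_\xi$ if $\xi=\eta$.

Suppose $\xi\neq\eta$.
Neither $S_\xi$ nor $S_\eta$ has nonzero invariants in $\Hom_F(S_\xi,S_\eta)$, and so $c$ vanishes on $\mathfrak aR'$.
By the K\"unneth formula, $c$ is then a coboundary on $R'$.
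A cocycle which vanishes on the ideal $R'$ takes $R'$-invariant values, and hence is zero.
Thus $\dim Z=d^2$, and the fibre of $X_n$ vanishes.
Consequently, $I^mX_n=0$ for some $m$.

Suppose $\xi=\eta$.
By Lemma~\ref{lemma:hom} the restrictions of the cocycles $c$ to $\mathfrak aR'$ span at most one dimension.
By Lemma~\ref{lemma:ext}, those which vanish on $\mathfrak aR'$ are coboundaries on $R'$, and these span $d^2-1$ dimensions.
Hence $Y_{2n+N}\to Y_n$ has rank at most $d^2$ on this fibre.
Its composite with $Y_n\to Q$ already has rank $d^2$, so $X_{2n+N}\to X_n$ is zero on this fibre.
This holds for all $\xi$, and $X_n/IX_n$ is a free $C$-module, so $X_{2n+N}$ maps into $IX_n$.
Repeating the step from $n$ to $2n+N$ a total of $m$ times completes the proof.
\end{proof}

Write $g\cdot\theta=\rho(g)\theta\rho(g)^{-1}$ for $\theta\in\cD$, and define
\[
K=\{\theta\in\cD:\ \ord(g\cdot\theta-\theta)-\omega(g)\to\infty\ \text{ as }\ \omega(g)\to\infty\}.
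\]
This is a closed $G$-invariant subring of $\cD$.

\begin{lemma}\label{lemma:field}
We have $\gr K=C$, and $K\cong k((\tau))$.
\end{lemma}

\begin{proof}
The inclusion $\gr K\subseteq C$ follows from~(L3).
Conversely, let $\theta\in\cD$ have order $j$ and symbol in $C$, and put $\gamma(g)=g\cdot\theta-\theta$.
Suppose that
\[
\ord\gamma(g)\ge\omega(g)+j+e\quad\text{for all $g\in G_n$,}
\]
as is the case for $e=1$ and $n=n_0$.
We have
\begin{gather*}
\gamma(gh)=\gamma(g)+g\cdot\gamma(h),\qquad \gamma(g^p)=(g-1)^{p-1}\cdot\gamma(g),\\
\gamma\bigl((g,h)\bigr)=(1-ghg^{-1})\cdot\gamma(g)+\bigl(g-(g,h)\bigr)\cdot\gamma(h).
\end{gather*}
Hence, sending $\bar g$ to the class of $\gamma(g)$ in degree $\omega(g)+j+e$ defines a homogeneous restricted cocycle $\cL_{\ge n}\to\cE$.
By Lemma~\ref{lemma:cocycle} we can change $\theta$ by an operator of order at least $j+e$ so that our supposition holds for $e+1$, with a larger $n$.
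These corrections converge, and their limit lies in $K$.
Thus $\gr K=C$.

It follows that $K$ is a complete valued division ring of characteristic $p$, with residue field $k$.
A Teichm\"uller lift embeds $k$ in $K$.
Averaging a lift of $\tau$ over its conjugates under $k^\times$ gives a lift which commutes with $k$.
We call it $\tau$ again, and then $K=k((\tau))$.
\end{proof}

Thus $M$ is a $d$-dimensional vector space over $K$, where $\ord\tau=N$.
Each $\rho(g)$ is semilinear with respect to the automorphism $\sigma_g:\theta\mapsto g\cdot\theta$ of $K$, which belongs to the Nottingham group of $K$.
We call
\[
\delta(g)=\ord(\sigma_g-1)=\ord(\sigma_g\tau-\tau)-N
\]
the {\em depth} of $g$.
By definition of $K$ we have $\delta(g)-\omega(g)\to\infty$.
We are ready for the main result of this section.

\begin{theorem}\label{thm:tangent}
There is an absolutely simple filtered Lie algebra $\g$ over $K$, with $\gr\g\cong\cL$,
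on which each $g\in G$ acts as a $\sigma_g$-semilinear automorphism $\Ad g$, in such a way that:
\begin{itemize}
\item[(a)] $\ord(\Ad g-1)=\omega(g)$ for $g\in G_{n_0}$;
\item[(b)] for each $Y\in\g$ of order $j$ there are elements $g_i$, lying in $G_{Np^i+j}$ for almost all $i$, with
$\lim_{\cU}\tau^{-p^i}(\Ad g_i-1)=\ad Y$.
\end{itemize}
\end{theorem}

\begin{proof}
Use coordinates on $M$ relative to a lift of a homogeneous $C$-basis of $\cL$.
Then $\rho(g)=h_g\sigma_g$, where $h_g$ is $K$-linear and $\ord(\rho(g)-h_g)\ge\delta(g)$.
If $v\in M$ is represented by $(g_i)$, we set
\[
\alpha(v)=\lim_{\cU}\tau^{-p^i}(\rho(g_i)-1)=\lim_{\cU}\tau^{-p^i}(h_{g_i}-1)\in\End_K(M).
\]
The limit on the right exists by local compactness, and equals the other because $\delta(g)-\omega(g)\to\infty$.
The map $\alpha$ is additive, preserves orders, and has symbol $\ad:\cL\to\End_C(\cL)$.
It is $G$-equivariant, because $(\sigma_g\tau/\tau)^{p^i}\to1$.

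We claim that $\g=\alpha(M)$ is a $K$-subspace.
Let $\mathcal H$ consist of the additive maps $\beta:M\to\End_K(M)$ of finite order, together with zero,
for which $\ord(g\cdot\beta-\beta)-\omega(g)\to\infty$.
This set contains $\alpha$, and is closed under sums and under multiplication by $K$ on either side.
The symbol of an element of $\mathcal H$ commutes with some $\cL_{\ge n}$.
By~(L3) and Lemma~\ref{lemma:hom}, that symbol is a $C$-multiple of $\ad$.
Successive approximation now gives $\mathcal H=\alpha K$.
In particular $K\alpha\subseteq\alpha K$, which proves the claim.

Let $\Ad g$ be conjugation by $\rho(g)$ on $\g$.
Then~(a) holds because $\alpha$ is equivariant and preserves orders.
For $Y=\alpha(v)$ and $Y'\in\g$ we have
\[
\tau^{-p^i}(\Ad g_i-1)Y'=\bigl[\tau^{-p^i}(\rho(g_i)-1),\,Y'\bigr]\rho(g_i)^{-1}\longrightarrow[Y,Y'].
\]
This shows that $\g$ is a Lie subalgebra of $\End_K(M)$, and proves~(b).
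Finally, $\gr\g=\ad\cL\cong\cL$.
So $\ad\g$ generates $\End_K(\g)$ by~(L2), and $\g$ is absolutely simple.
\end{proof}

\section{The role of sandwiches}\label{sec:sandwich}

In the Nottingham group itself one has $\delta(g)=p\,\omega(g)$.
Such a linear relation turns out to be peculiar to the Witt algebra.

\begin{lemma}\label{lemma:depth}
If $S\otimes_kF\neq\bW_1$, then $\delta(g)/\omega(g)\to\infty$ as $\omega(g)\to\infty$.
\end{lemma}

\begin{proof}
Let $D(n)$ be the minimum of $\delta$ on $G_n$, which is positive and possibly infinite.
By Lemma~\ref{lemma:standard}, Equation~\eqref{eq:standard} fails for some homogeneous $a_0,\dots,a_4\in\cL$, which we may take of nonnegative degrees.
Let $l_0$ be the sum of those degrees.
For a multiple $\nu\ge n_0$ of $N$ choose $g_j\in G_\nu$ with $\bar g_j=\tau^{\nu/N}a_j$, and put
\[
w=\prod_\pi\bigl(g_{\pi1},(g_{\pi2},(g_{\pi3},(g_{\pi4},g_0)))\bigr)^{\sgn\pi}.
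\]
Then $\omega(w)=5\nu+l_0$.

By Taylor's formula, with Hasse derivatives, $\sigma_{g_j}$ equals $1+v_j$ modulo operators of order $2D(\nu)$.
Here $v_j=(\sigma_{g_j}\tau-\tau)\,d/d\tau$ has order at least $D(\nu)$.
Hence, modulo operators of order $6D(\nu)$, we have
\[
\sigma_w\equiv1+s_4(\ad v_1,\dots,\ad v_4)\,v_0=1.
\]
The elements of depth at least $6D(\nu)$ form a closed normal subgroup, so~(L2) yields $D(5\nu+l_0+l)\ge6D(\nu)$.
Since $D$ is nondecreasing, iteration gives $D(n)/n\to\infty$.
\end{proof}

Let $K'$ be a finite extension of $K$, and suppose $S\otimes_kF\neq\bW_1$.
By Hensel's lemma, an automorphism of $K$ close to the identity extends uniquely to an automorphism of the separable closure of $K$ in $K'$
which is close to the identity, with a bounded loss of depth.
It then extends uniquely to $K'$, and its depth is divided by a fixed power of $p$.
Thus an open subgroup of $G$ acts on $K'$, and semilinearly on $\g'=\g\otimes_KK'$.
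Lemma~\ref{lemma:depth} remains true for the depth on $K'$.
Writing $\Ad g$ in a basis of $\g$ as a matrix times a field automorphism,
we see that assertion~(b) of Theorem~\ref{thm:tangent} remains true for operators on $\g'$.

\begin{lemma}\label{lemma:sandwich}
The algebra $\g$ contains no sandwich.
If $S\otimes_kF\neq\bW_1$, then neither does $\g\otimes_K\bar K$.
\end{lemma}

\begin{proof}
Let $K'=K$ in the first case, and let $K'$ be any finite extension of $K$ in the second.
The span of the sandwiches of $\g'$ is invariant under all semilinear automorphisms.
By Theorem~\ref{thm:tangent}(b) it is invariant under $\ad\g$, and so it is an ideal.
The Lie product of two sandwiches is a sandwich or zero, so this ideal is nilpotent by Jacobson's refinement of Engel's theorem.
Since $\g'$ is simple, the ideal is zero.
\end{proof}

One classical algebra needs separate attention.
The obstruction is the inseparability of the isogeny $\mathrm{SL}_n\to\mathrm{PGL}_n$, a phenomenon familiar from Pink's work~\cite{Pink} on compact linear groups.

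\begin{lemma}\label{lemma:psl}
If $S\otimes_kF\neq\bW_1$, then $\g\otimes_K\bar K$ is not $\psl_n$ with $p\mid n$.
\end{lemma}

\begin{proof}
Suppose $\g'=\psl_n(K')$ for some finite extension $K'$.
In a basis defined over $\Fp$ write $\Ad g=h_g\sigma_g$, where $h_g$ is a $K'$-linear automorphism.
The group $\mathrm{PGL}_n$ is a closed subgroup of $\mathrm{GL}(\psl_n)$, and has index two in the automorphism group, see~\cite{St}.
So, when $\omega(g)$ is large, $h_g$ is represented by a matrix $\hat h_g\in\mathrm{GL}_n(K')$ with $\ord(\hat h_g-1)\ge\omega(g)-O(1)$.
Here and below $O(1)$ does not depend on $g$, nor on the parameters $e$ and $\nu$ to be introduced.

Commutators of lifts define a surjection $\bigwedge^2\psl_n\to\mathfrak{sl}_n$.
It does not vanish on the kernel of $\bigwedge^2\psl_n\to\psl_n$, and that kernel is spanned by elements of $\bigwedge^2_K\g$.
Hence there are $Y_j,Z_j\in\g$ of nonnegative order, with lifts $\hat Y_j,\hat Z_j\in\mathfrak{sl}_n(K')$, such that
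\[
\sum_j[Y_j,Z_j]=0,\qquad \sum_j[\hat Y_j,\hat Z_j]=\lambda\cdot1\neq0.
\]
Fix a large integer $e$.
By Theorem~\ref{thm:tangent}(b) there are arbitrarily large $\nu=Np^i$, and elements $a_j,b_j\in G_\nu$, such that
\[
\Ad a_j\equiv1+\tau^{p^i}\ad Y_j,\qquad \Ad b_j\equiv1+\tau^{p^i}\ad Z_j
\]
modulo order $\nu+e$.
We may take $\hat h_{a_j}\equiv1+\tau^{p^i}\hat Y_j$ and $\hat h_{b_j}\equiv1+\tau^{p^i}\hat Z_j$ modulo order $\nu+e-O(1)$.

Let $A$ be the quotient of the valuation ring of $K'$ by the elements of order at least $3n\nu$.
By Lemma~\ref{lemma:depth}, $G_\nu$ acts trivially on $A$ when $\nu$ is large.
So $g\mapsto h_g$ induces a homomorphism $G_\nu\to\mathrm{PGL}_n(A)$, with open kernel.
By Theorem~\ref{thm:tangent}(a) the element $w=\prod_j(a_j,b_j)$ lies in $G_{2\nu+e}$.
By~(L1) there is a product $w'$ of commutators $(a,b)$, with $a,b\in G_\nu$ and $\omega(a)+\omega(b)\ge2\nu+e$, such that $ww'$ lies in that kernel.

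Replace each entry $g$ of the commutators in $ww'$ with $\hat h_g$.
The result is a product of commutators in $\mathrm{GL}_n(A)$, and is a scalar matrix $\mu$.
Hence $\mu^n=1$ in $A$.
However, $\mu\equiv1+\tau^{2p^i}\lambda$ modulo order $2\nu+e-O(1)$, and so $\mu-1$ has order $2\nu+\ord\lambda$ if $e$ is large enough.
Then $\mu^n-1$ has order at most $n(2\nu+\ord\lambda)<3n\nu$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lemma:module} we may assume that $S\otimes_kF$ is in the list~\eqref{eq:list}.
Suppose first that it is not $\bW_1$.
By Lemma~\ref{lemma:sandwich} and Premet's theorem, $\g\otimes_K\bar K$ is classical.
By Lemma~\ref{lemma:psl} it is not $\psl_n$ with $p\mid n$.
Now lift a homogeneous $C$-basis of $\cL$ to $\g$, adjoin an $N$th root of $\tau$ to $K$,
and use its powers to scale all basis elements to order zero.
They span a Lie algebra over the valuation ring whose reduction is $S$.
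This contradicts Lemma~\ref{lemma:degeneration}.

Hence $S\otimes_kF=\bW_1$, and $\g$ has dimension $p$.
By the classification~\cite{PS}, $\g$ is a form of the Witt algebra.
The Witt algebra and the ring $\bar K[x]/(x^p)$ have the same automorphism group scheme, see~\cite{Wat}.
Therefore $\g=\Der_K(E)$ for some $E=K[x]/(x^p-a)$, and each $\Ad g$ is induced by an automorphism of $E$ which extends $\sigma_g$.
If $a$ were a $p$th power in $K$ we could take $a=0$, and $x^{p-1}\,d/dx$ would be a sandwich, against Lemma~\ref{lemma:sandwich}.
So $E$ is the field $k((\varpi))$, where $\varpi^p=\tau$.

We obtain a continuous homomorphism from $G$ to the Nottingham group $\cN\cong\cN(k)$ of $E$.
By Theorem~\ref{thm:tangent}(a) it is injective on $G_{n_0}$, so its kernel is finite.
Let $\cN_m$ consist of the automorphisms which fix $\varpi$ modulo $\varpi^{m+1}$, so that $|\cN:\cN_m|=|k|^{m-1}$.
If $g\in G_{n_0}$ maps into $\cN_m$, then $\Ad g-1$ raises the $\varpi$-adic valuation on $\Der_K(E)$ by at least $m$.
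Any two norms on a finite-dimensional $K$-space are equivalent, and $\ord\varpi=N/p$, so $\omega(g)\ge mN/p-O(1)$.
Since $|G_{n_0}:G_n|=|k|^{pn/N+O(1)}$, the image of $G_{n_0}$ in $\cN/\cN_m$ has order at least $|k|^{m-O(1)}$.
Its index is thus bounded independently of $m$, and so the image of $G$ is open in $\cN$.
\end{proof}

\section{The hypotheses of the main theorem}\label{sec:hyp}

We end with two examples, which show that both restrictions in Theorem~\ref{thm:main} are needed.

\begin{rem}\label{rem:analytic}
A $p$-adic analytic group can be modelled on a non-classical algebra, even with respect to its lower central series.
Let $p>3$, let $\zeta$ be a primitive $p$th root of unity, and let $\varpi$ be a uniformizer of $\mathcal O=\Z_p[\zeta+\zeta^{-1}]$.
Fix a nonzero alternating form $\langle\ ,\ \rangle$ on $\Fp^2$.
Suitably scaled Pauli matrices give a basis $f_\alpha$ of $\mathfrak{sl}_p(\mathbb Q_p(\zeta))$, indexed by $0\ne\alpha\in\Fp^2$, with
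\[
[f_\alpha,f_\beta]=\frac{\zeta^{\langle\alpha,\beta\rangle}-\zeta^{-\langle\alpha,\beta\rangle}}{\zeta-\zeta^{-1}}\,f_{\alpha+\beta}.
\]
Their $\mathcal O$-span $\Lambda$ reduces modulo $\varpi$ to the Block algebra $S$ with product
$[f_\alpha,f_\beta]=\langle\alpha,\beta\rangle f_{\alpha+\beta}$, which is simple and not classical.
Since $p$ has valuation $(p-1)/2$ in $\mathcal O$, the Baker--Campbell--Hausdorff series makes $\varpi\Lambda$ into a pro-$p$ group.
Its lower central series consists of the $\varpi^i\Lambda$, and its graded Lie algebra is $S\otimes t\Fp[t]$.
\end{rem}

\begin{rem}\label{rem:char_5}
In characteristic five Lemma~\ref{lemma:degeneration} fails, and so does Theorem~\ref{thm:main}.
Premet found a filtration $(\mathfrak e_{(i)})$ of the Lie algebra of type $E_8$ whose graded algebra is $\bS_3$, also of dimension $248$,
see~\cite{Pr2} and~\cite[Theorem~3.1.3]{Pur}.
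Choose a finite field $k$ over which it is defined, and put $\Lambda=\sum_it^{-i}\mathfrak e_{(i)}[[t]]$.
The subgroups $G_n=\{g\in E_8(k((t))):(g-1)\Lambda\subseteq t^n\Lambda\}$ form a filtration of $G_1$,
and $G_n/G_{n+1}\cong t^n\Lambda/t^{n+1}\Lambda$ for large $n$.
Thus $G_1$ is a non-analytic pro-$5$ group modelled on a form of $\bS_3$.
\end{rem}

We have not determined the groups in case~(i) of Theorem~\ref{thm:main}, nor the complete list of simple Lie algebras which occur for $p\le5$.
Groups of finite width whose Lie algebras are not loop algebras of simple Lie algebras, such as those of~\cite{BG}, also lie outside the scope of our argument.

\end{document}
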